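\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\OR}{OR}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}

\title{Secret-key thresholds and bound information in erasure sources with arbitrary alphabets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The erasure source is a basic model of secret-key agreement. Two parties observe correlated symbols, and an eavesdropper sees both symbols except with probability $\eps$. Key agreement is known to be impossible up to a threshold $\eps_1$, at which the intrinsic information becomes positive, and possible above a threshold $\eps_2$, set by the largest odds ratio in the joint distribution. The two coincide when one party is binary, but the range between them has remained open on larger alphabets. We show that $\eps_1$ is the true threshold if and only if $\eps_1=\eps_2$. Every other joint distribution has an interval of erasure probabilities with bound information, that is, with secrecy that is costly to create and cannot be extracted. We also show that the true threshold is at least $\eps_2/(m-1)$, where $m$ is the size of the smaller alphabet, whereas $\eps_1/\eps_2$ can be arbitrarily small already for $m=3$. The threshold is asymptotic to $\eps_2$ for generic strongly correlated sources, and equals $\eps_2$ on an explicit open set of sources with $\eps_1<\eps_2$. The proofs use selection rules that cancel the odds ratios of the source and need to overlap only in pairs. We do not determine the exact threshold of every source. Finally, we prove that the Gohari--Anantharam bound cannot replace $m-1$ by an absolute constant.
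\end{abstract}

\section*{Introduction}

Two parties who share correlated data can sometimes turn them into a secret key by public discussion, even when an eavesdropper is better informed than either of them \cite{maurer,ac}. The first question to ask of such data is whether any key can be obtained. It is difficult because a protocol may process arbitrarily many observations together and may discard almost all of them.

The erasure source of Maurer and Wolf \cite{mw} is one of the simplest settings in which this difficulty appears. In each round the parties receive a pair of symbols from a fixed table of probabilities. The eavesdropper learns the whole pair, unless her observation is erased. More erasures can only help the parties, so each table has a threshold erasure probability at which key agreement becomes possible.

Maurer and Wolf bounded the key rate by the \emph{intrinsic information} and asked whether a key can be obtained whenever this quantity is positive. For erasure sources they showed that it vanishes up to a level $\eps_1$, and that $\eps_1$ is the threshold for the symmetric binary table. Gohari, G\"unl\"u and Kramer \cite{ggk} later showed that a key exists above a level $\eps_2$ determined by the largest odds ratio of the table. They also showed that $\eps_1=\eps_2$ when either party is binary. On larger alphabets the levels differ, and their ratio is unbounded.

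Gisin and Wolf \cite{gw} conjectured that some sources have positive intrinsic information and no key, a phenomenon called \emph{bound information}. Pauwels, Gisin and Renner \cite{pgr} recently proved this conjecture. They used the fact that an eavesdropper can be more informative than a variable that she is unable to simulate. A related converse has since been obtained for quantum key distribution \cite{sbe}. To our knowledge, however, no erasure source with $\eps_1<\eps\le\eps_2$ has been shown either to yield a key or not to. It has therefore remained unknown whether $\eps_1$, $\eps_2$ or neither describes the threshold.

In this article we determine exactly when $\eps_1$ is the threshold: this happens only if $\eps_1=\eps_2$. We then show that $\eps_2$ is always correct up to a factor depending on the alphabet size alone, and that it is exactly correct on an open set of tables with $\eps_1<\eps_2$. Our starting point is the behavior of the odds ratio under selection \cite{cornfield}. Selection on each party's symbol separately leaves it unchanged, while selection on the pair can cancel it. The level $\eps_1$ corresponds to one such cancellation that works for the whole table. We show that it is enough to supply one for each pair of cells. We close with a limitation of the approach on large alphabets, where the exact threshold remains open.

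\section*{Setup and observed data}

Let $p$ be a probability table on $\X\times\Y$, where $\X$ and $\Y$ are finite sets with at least two elements, and put $m=\min(|\X|,|\Y|)$. We call $w=(x,y)$ a \emph{cell} and write $W=(X,Y)$ for a draw from $p$. Independently of $W$, an erasure occurs with probability $\eps$, and
\[
Z=\begin{cases} \mathsf e & \text{if an erasure occurs},\\ W & \text{otherwise}.\end{cases}
\]
Alice, Bob and Eve observe $n$ independent copies of $X$, $Y$ and $Z$, respectively. Alice and Bob may use private randomness and exchange any number of authenticated public messages. The \emph{secret-key capacity} $S(X;Y\|Z)$ is the supremum of the rates, in bits per copy, at which they can produce a nearly uniform common key with vanishing error and vanishing rate of leakage to Eve.

We assume throughout that every cell has positive probability. Nothing is lost by this. If all symbols occur but some cell is empty, then a key exists for every $\eps>0$ \cite{ggk}.

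We use two upper bounds on the capacity. The first is the intrinsic information \cite{mw},
\[
I(X;Y\downarrow Z)=\min_{W\to Z\to T} I(X;Y\mid T),
\]
where the minimum is attained with a finite alphabet for $T$ \cite{crw}. It is also a lower bound on the rate of secret bits needed to create the source \cite{rw}. A source has \emph{bound information} if $S(X;Y\|Z)=0<I(X;Y\downarrow Z)$. The second is the bound of Gohari and Anantharam \cite{ga}, in the form stated in \cite{ggk}:
\begin{equation}\label{eq:ga}
S(X;Y\|Z)\le B:=\inf_{J}\Big\{I(X;Y\mid J)+\max_{(U,V)\to W\to (Z,J)}\big[I(U;J\mid V)-I(U;Z\mid V)\big]\Big\}.
\end{equation}
The infimum is over finite random variables $J$ jointly distributed with $(W,Z)$.

\section*{Thresholds for the erasure source}

Our target is the threshold
\[
\eps^*=\sup\{\eps: S(X;Y\|Z)=0\}.
\]
The capacity is nondecreasing in $\eps$, so it is zero below $\eps^*$ and positive above it.

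For cells $w=(x,y)$ and $w'=(x',y')$, we call $k=(x,y')$ and $k'=(x',y)$ their \emph{cross cells} and define the odds ratio
\[
\OR(w,w')=\frac{p(w)\,p(w')}{p(k)\,p(k')}.
\]
A function $r:\X\times\Y\to[0,1]$ is a \emph{null selection} if the entrywise product $rp$ has rank at most one. In other words, if a draw $w$ is retained with probability $r(w)$, then $X$ and $Y$ are independent among the retained draws. The two known levels are
\[
\eps_1=\max_{r\text{ null}}\ \min_w r(w),
\qquad
\eps_2=\Big\{\max_{w,w'}\OR(w,w')\Big\}^{-1/2}.
\]
The first is one minus the deviation from independence of \cite{mw}; it is expressed through cycles of the table in \cite{ggk}. We rely on the following published results:
\begin{enumerate}[label=(\roman*)]
\item if $\eps\le\eps_1$, then $S(X;Y\|Z)=I(X;Y\downarrow Z)=0$ \cite[Theorems 14 and 15]{mw};
\item if $\eps>\eps_2$, then $S(X;Y\|Z)>0$ \cite{ggk}.
\end{enumerate}
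Thus $0<\eps_1\le\eps^*\le\eps_2\le 1$.

Multiplying the rows and columns of $p$ by positive constants changes neither the odds ratios nor the set of null selections. We will therefore specify tables only up to such factors.

\section*{Illustrative example}

We first explain the argument on the \emph{triangular source}. Here $\X=\Y=\{1,\dots,m\}$ and, for some $0<q<1$,
\begin{equation}\label{eq:tri}
p(x,y)\propto\begin{cases}1 & x\ge y,\\ q & x<y.\end{cases}
\end{equation}
Every odds ratio is $q$, $1$ or $1/q$, so $\eps_2=q^{1/2}$.

\subsection*{Cancelling the odds ratio by selection}

A selection supported on a $2\times2$ subtable with cells $w,w',k,k'$ is null exactly when
\begin{equation}\label{eq:cancel}
\underbrace{\OR(w,w')}_{\text{source}}\times
\underbrace{\frac{r(w)\,r(w')}{r(k)\,r(k')}}_{\text{selection}}=1,
\end{equation}
provided its four values are positive. A null selection on the whole table satisfies \eqref{eq:cancel} on every subtable, and this constrains longer cycles too. For the triangular source, the rank-one condition gives
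\[
\prod_{i=1}^m r(i,i)=q^{m-1}\,r(m,1)\prod_{i=1}^{m-1} r(i,i+1)\le q^{m-1}.
\]
The null selection $r(x,y)=q^{\{(y-x-1)\bmod m\}/m}$ attains this bound, so $\eps_1=q^{1-1/m}$. For $m\ge3$ and small $q$, this is far below $\eps_2$.

\subsection*{Selecting two rows at a time}

The long cycles disappear if only two rows are retained. For $m=3$, take
\[
p\propto\begin{pmatrix}1&q&q\\1&1&q\\1&1&1\end{pmatrix},
\qquad
r=\begin{pmatrix}q^{1/2}&1&q^{1/2}\\1&q^{1/2}&1\\0&0&0\end{pmatrix}.
\]
The first two rows of $rp$ are proportional, so $r$ is null. It retains every cell in those rows with probability at least $q^{1/2}$. There is a similar selection for each of the other two pairs of rows.

Each row belongs to two pairs. After halving the three selections, we can therefore run them as mutually exclusive events. No event covers all nine cells, but any two cells lead to a common event with probability at least $q^{1/2}/2$. We will see that this excludes key agreement for $\eps\le q^{1/2}/2$. At $q=10^{-6}$, for instance, the known range $10^{-4}\le\eps^*\le10^{-3}$ narrows to $5\times10^{-4}\le\eps^*\le10^{-3}$. As $q\to0$, the ratio of the old endpoints diverges, while that of the new endpoints stays equal to two.

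\section*{Vanishing of the key capacity}

We now state the general conditions and their consequences.

\subsection*{Overlap conditions}

Consider a finite family of functions $r_j:\X\times\Y\to[0,1]$ with the following properties.
\begin{enumerate}[label=(A\arabic*),ref=A\arabic*]
\item\label{a1} \emph{Cancellation.} Each $r_j$ is a null selection.
\item\label{a2} \emph{Mutual exclusivity.} For every cell $w$, we have $\sum_j r_j(w)\le1$.
\item\label{a3} \emph{Pairwise overlap.} For all cells $w\ne w'$ and all $0<\lambda<1$,
\[
O_\lambda(w,w'):=\sum_j\frac{r_j(w)\,r_j(w')}{\lambda r_j(w)+(1-\lambda)r_j(w')}\ \ge\ \eps,
\]
with the convention $0/0=0$.
\end{enumerate}
Conditions \ref{a1} and \ref{a2} say that the selections are strata of a variable that makes $X$ and $Y$ independent. Condition \ref{a3} limits how well this variable distinguishes any two cells. Each summand is at least the smaller of its two arguments, so \ref{a3} follows from
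\begin{equation}\label{eq:min}
\sum_j\min\{r_j(w),r_j(w')\}\ge\eps\qquad\text{for all }w\ne w'.
\end{equation}

\begin{proposition}\label{p:crit}
If some family satisfies \ref{a1}--\ref{a3}, then $S(X;Y\|Z)=0$.
\end{proposition}
\begin{proof} See eAppendix 1. \end{proof}

\begin{remark}
Proposition \ref{p:crit} combines known tools. An erasure channel is less noisy than another channel when the contraction coefficient of the latter is at most $1-\eps$ \cite{pw}. That coefficient is the same for relative entropy and $\chi^2$-divergence \cite{ag}, and is determined by pairs of inputs \cite{op}. The conclusion then follows from \eqref{eq:ga}. Comparing Eve with a variable that she cannot simulate is also the mechanism in \cite{pgr}. We include a direct proof; our contribution lies in the constructions that follow.
\end{remark}

\subsection*{The threshold up to a constant factor}

For distinct rows $x$ and $x'$, define
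\[
D(x,x')=\max_{y,y'}\OR\{(x,y),(x',y')\}^{1/2}.
\]
This function is symmetric, and $2\log D$ is Hilbert's projective distance between the two rows \cite{birkhoff}. By definition, $1/\eps_2$ is the largest value of $D$. The next result says that $1/\eps^*$ is at most its largest row sum.

\begin{proposition}\label{p:factor}
For every table $p$, we have $S(X;Y\|Z)=0$ whenever
\[
\eps\le\Big\{\max_x\sum_{x'\ne x}D(x,x')\Big\}^{-1}.
\]
The same holds with rows and columns interchanged. In particular,
\begin{equation}\label{eq:factor}
\frac{\eps_2}{m-1}\le\eps^*\le\eps_2 .
\end{equation}
\end{proposition}
\begin{proof} See eAppendix 2. \end{proof}

For $m=2$ this recovers the exact threshold of \cite{ggk}. For larger $m$ it gives the correct order on every fixed alphabet. The triangular source shows that $\eps_1$ does not.

\begin{remark}
The bound becomes exact for generic strongly correlated sources. Let $p_s\propto p^s$ be the entrywise power of $p$. Its levels are $\eps_1(p)^s$ and $\eps_2(p)^s$, and Proposition \ref{p:factor} gives
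\[
1\le\frac{\eps_2(p_s)}{\eps^*(p_s)}\le\max_x\sum_{x'\ne x}\{\eps_2(p)D(x,x')\}^s,
\]
where $D$ is computed from $p$. Hence $\eps^*(p_s)^{1/s}\to\eps_2(p)$ for every $p$. If only one pair of rows attains the largest value of $D$, as is the case for almost every $p$, then $\eps^*(p_s)/\eps_2(p_s)\to1$ exponentially fast.
\end{remark}

\begin{remark}
The table $p_s$ arises in practice from repetition coding \cite{maurer}. If the parties keep only blocks of length $s$ in which each of them sees a constant string, they obtain the erasure source with table $p_s$ and erasure probability $\eps^s$. When $\eps<\eps_2$ and $(\eps_2/\eps)^s\ge m-1$, no subsequent protocol can extract a key from these blocks.
\end{remark}

\subsection*{When intrinsic information gives the threshold}

Proposition \ref{p:factor} improves on $\eps_1$ when the two levels are far apart. A different construction shows that any gap between them is enough.

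\begin{proposition}\label{p:dich}
For every table $p$, the following statements are equivalent:
\begin{enumerate}[label=\upshape(\alph*)]
\item $\eps_1<\eps_2$;
\item $\eps_1<\eps^*$;
\item the source has bound information for some erasure probability.
\end{enumerate}
When they hold, the source has bound information for every $\eps\in(\eps_1,\eps^*)$.
\end{proposition}
\begin{proof} See eAppendix 3. \end{proof}

This answers the question of Maurer and Wolf for every erasure source. Positive intrinsic information guarantees a key at all erasure probabilities precisely for the tables with $\eps_1=\eps_2$.

\begin{remark}
The proof uses the full condition \ref{a3}, rather than \eqref{eq:min}. It matters that a selection can improve the overlap of two cells by order $\gamma$ while retaining one of them with probability only $\gamma^2$.
\end{remark}

\subsection*{The exact threshold on an open set}

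Suppose that $m\ge3$, and write $t=1/\eps_2$ and $L=3|\X||\Y|$. Number the rows and columns so that $\OR\{(1,1),(2,2)\}=t^2$. Rescale them to obtain the table $\bar p$ with
\[
\bar p(1,1)=\bar p(2,2)=t,\qquad \bar p(1,2)=\bar p(2,1)=1,
\]
and
\[
\max\{\bar p(x,1),\bar p(x,2)\}=\max\{\bar p(1,y),\bar p(2,y)\}=t\qquad(x,y\ge3).
\]
We consider two conditions.
\begin{enumerate}[label=(B\arabic*),ref=B\arabic*]
\item\label{b1} \emph{An isolated largest odds ratio.} In every $2\times2$ subtable other than $\{1,2\}\times\{1,2\}$, both odds ratios are at most $(t/L)^2$.
\item\label{b2} \emph{No small outer cell.} For all $x,y\ge3$, we have $\bar p(x,y)\ge L$.
\end{enumerate}

\begin{proposition}\label{p:exact}
Under \ref{b1} and \ref{b2}, we have $S(X;Y\|Z)>0$ if and only if $\eps>\eps_2$. For all alphabet sizes of at least three and every $\eta>0$, these conditions hold on a nonempty open set of tables with $\eps_1<\eta\,\eps_2$.
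\end{proposition}
\begin{proof} See eAppendix 4. \end{proof}

For such tables with $\eps_1<\eps_2$, all three regimes are determined. The intrinsic information is zero on $[0,\eps_1]$, there is bound information on $(\eps_1,\eps_2]$, and a key exists on $(\eps_2,1]$. One example is
\[
p\propto\begin{pmatrix}t&1&t\\1&t&1000\\1000&t&t^2\end{pmatrix},\qquad t>10^6,
\]
for which $\eps^*=1/t$ and $\eps_1\le100\,t^{-4/3}$.

\section*{Sensitivity to the alphabet size}

One might hope to replace $m-1$ in \eqref{eq:factor} by an absolute constant through a better choice of selections. The triangular source rules this out, even if the bound \eqref{eq:ga} is used in full.

\begin{proposition}\label{p:limit}
Consider the triangular source \eqref{eq:tri} with $q\le1/2$, and let $\ell=\lceil\log_2(1/q)\rceil$. Then the bound $B$ in \eqref{eq:ga} is positive whenever
\[
\eps>4(\ell+1)\Big(q+\frac1m\Big).
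\]
\end{proposition}
\begin{proof} See eAppendix 5. \end{proof}

At $q=1/m$ we have $\eps_2=m^{-1/2}$, while $B$ vanishes only for $\eps=O(m^{-1}\log m)$. Any version of \eqref{eq:factor} proved by showing that $B=0$ must therefore lose a factor of order at least $m^{1/2}/\log m$. This is a statement about the bound. It does not show that these sources yield a key.

\section*{Discussion}

We have shown that the level at which an erasure source acquires intrinsic information is its secrecy threshold only when it coincides with the level set by the largest odds ratio. In every other case there is an interval of bound information. Thus bound information occurs throughout one of the standard models of key agreement, starting with three symbols per party. On a fixed alphabet, the largest odds ratio determines the threshold up to a constant factor, and for an open set of tables it does so exactly.

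Our impossibility results allow arbitrary block lengths and any amount of interaction. They also extend to erasure probabilities that depend on the cell, with $\eps$ replaced by the largest of them. In that setting Eve can discard some of her observations to make the erasure probability constant. The intrinsic information may change under this operation, so Proposition \ref{p:dich} does not extend in the same way.

We have not determined whether $\eps^*=\eps_2$ for every table, even for $m=3$. Proposition \ref{p:limit} shows what a full answer would involve on large alphabets. Either some protocol operates below $\eps_2$, or the capacity vanishes over a wide range on which the Gohari--Anantharam bound is positive. The triangular source is a natural case in which to distinguish these possibilities.

\begin{thebibliography}{99}
\bibitem{maurer} Maurer, U. M. Secret key agreement by public discussion from common information. \emph{IEEE Trans. Inf. Theory} \textbf{39}, 733--742 (1993).
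\bibitem{ac} Ahlswede, R. \& Csisz\'ar, I. Common randomness in information theory and cryptography. I. Secret sharing. \emph{IEEE Trans. Inf. Theory} \textbf{39}, 1121--1132 (1993).
\bibitem{mw} Maurer, U. M. \& Wolf, S. Unconditionally secure key agreement and the intrinsic conditional information. \emph{IEEE Trans. Inf. Theory} \textbf{45}, 499--514 (1999).
\bibitem{ggk} Gohari, A., G\"unl\"u, O. \& Kramer, G. Coding for positive rate in the source model key agreement problem. \emph{IEEE Trans. Inf. Theory} \textbf{66}, 6303--6323 (2020). arXiv:1709.05174.
\bibitem{gw} Gisin, N. \& Wolf, S. Linking classical and quantum key agreement: is there ``bound information''? In \emph{CRYPTO 2000}, 482--500.
\bibitem{pgr} Pauwels, J., Gisin, N. \& Renner, R. Bipartite bound information exists. arXiv:2607.25838 (2026).
\bibitem{sbe} Sun, S., Bhatti, D. \& Elkouss, D. Existence of bound secrecy in quantum key distribution. arXiv:2611.37185 (2026).
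\bibitem{cornfield} Cornfield, J. A method of estimating comparative rates from clinical data. \emph{J. Natl. Cancer Inst.} \textbf{11}, 1269--1275 (1951).
\bibitem{crw} Christandl, M., Renner, R. \& Wolf, S. A property of the intrinsic mutual information. In \emph{Proc. IEEE Int. Symp. Inf. Theory}, 258 (2003).
\bibitem{rw} Renner, R. \& Wolf, S. New bounds in secret-key agreement: the gap between formation and secrecy extraction. In \emph{EUROCRYPT 2003}, 562--577.
\bibitem{ga} Gohari, A. A. \& Anantharam, V. Information-theoretic key agreement of multiple terminals. Part I. \emph{IEEE Trans. Inf. Theory} \textbf{56}, 3973--3996 (2010).
\bibitem{pw} Polyanskiy, Y. \& Wu, Y. Strong data-processing inequalities for channels and Bayesian networks. In \emph{Convexity and Concentration}, 211--249 (Springer, 2017).
\bibitem{ag} Ahlswede, R. \& G\'acs, P. Spreading of sets in product spaces and hypercontraction of the Markov operator. \emph{Ann. Probab.} \textbf{4}, 925--939 (1976).
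\bibitem{op} Ordentlich, O. \& Polyanskiy, Y. Strong data processing constant is achieved by binary inputs. \emph{IEEE Trans. Inf. Theory} \textbf{68}, 1480--1481 (2022).
\bibitem{birkhoff} Birkhoff, G. Extensions of Jentzsch's theorem. \emph{Trans. Amer. Math. Soc.} \textbf{85}, 219--227 (1957).
\end{thebibliography}

\clearpage

\section*{eAppendix 1. Proof of Proposition \ref{p:crit}}

The capacity is zero at $\eps=0$. If \ref{a3} holds with $\eps=1$, it holds for every smaller $\eps$, and the contraction bound below passes to the limit. We may therefore take $0<\eps<1$.

Add selections supported on single cells until $\sum_jr_j(w)=1$ for every $w$. These are null and do not change the overlaps. Define $J$, independent of $Z$ given $W$, by $\Pr(J=j\mid W=w)=r_j(w)$. By \ref{a1},
\begin{equation}\label{eq:ci}
I(X;Y\mid J)=0.
\end{equation}
For a law $Q$ on the cells, write $Qr$ for the resulting law of $J$.

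\subsection*{Contraction of variances}

Fix a function $c$ of $J$. Let $\mu(w)$ and $\sigma^2(w)$ be the conditional mean and variance of $c(J)$ given $W=w$. Take $w\ne w'$ and $0<\lambda<1$, and put $\nu_j=\lambda r_j(w)+(1-\lambda)r_j(w')$. Summing the identity
\[
\lambda(1-\lambda)\{r_j(w)-r_j(w')\}^2+r_j(w)r_j(w')
=\nu_j\{(1-\lambda)r_j(w)+\lambda r_j(w')\}
\]
after division by $\nu_j$, over those $j$ with $\nu_j>0$, gives
\[
\lambda(1-\lambda)\sum_j\frac{\{r_j(w)-r_j(w')\}^2}{\nu_j}=1-O_\lambda(w,w')\le1-\eps .
\]
With $\Delta=\mu(w)-\mu(w')$, it follows that
\begin{align*}
\lambda(1-\lambda)\Delta^2
&=\lambda(1-\lambda)\Big[\sum_j\{c(j)-\E_\nu c\}\{r_j(w)-r_j(w')\}\Big]^2\\
&\le(1-\eps)\Var_\nu(c)\\
&=(1-\eps)\big\{\lambda(1-\lambda)\Delta^2+\lambda\sigma^2(w)+(1-\lambda)\sigma^2(w')\big\}.
\end{align*}
The first line holds because both sets of probabilities sum to one. The second is the Cauchy--Schwarz inequality, and the third is the law of total variance. Rearranging and minimizing over $\lambda$, we find
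\[
|\mu(w)-\mu(w')|\le\kappa\{\sigma(w)+\sigma(w')\},\qquad \kappa^2=\frac{1-\eps}{\eps}.
\]
The intervals $[\mu(w)-\kappa\sigma(w),\,\mu(w)+\kappa\sigma(w)]$ thus intersect in pairs, and so have a common point $\mu_0$. For any law $Q$,
\[
\Var_Q(\mu)\le\E_Q(\mu-\mu_0)^2\le\kappa^2\E_Q\sigma^2 .
\]
Since $\Var_{Qr}(c)=\Var_Q(\mu)+\E_Q\sigma^2$, this is equivalent to
\begin{equation}\label{eq:var}
\Var_Q(\mu)\le(1-\eps)\Var_{Qr}(c).
\end{equation}

\subsection*{Contraction of information}

Let $d$ be a function on the cells that sums to zero and vanishes outside the support of $Q$. Put $(dr)_j=\sum_wd(w)r_j(w)$, and take $c(j)=(dr)_j/(Qr)_j$ on the support of $Qr$ and zero elsewhere. Then $c$ has mean zero under $Qr$, and its variance is $\chi=\sum_j(dr)_j^2/(Qr)_j$. By the Cauchy--Schwarz inequality and \eqref{eq:var},
\[
\chi^2=\Big\{\sum_wd(w)\mu(w)\Big\}^2
\le\Var_Q(\mu)\sum_w\frac{d(w)^2}{Q(w)}
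\le(1-\eps)\,\chi\sum_w\frac{d(w)^2}{Q(w)}.
\]
Hence $\chi\le(1-\eps)\sum_wd(w)^2/Q(w)$. For $P\ll Q$, Taylor's formula gives the relative entropy, in nats, as
\[
\mathrm{KL}(P\|Q)=\int_0^1(1-s)\sum_w\frac{\{P(w)-Q(w)\}^2}{(1-s)Q(w)+sP(w)}\,ds .
\]
Applying the last inequality inside the integral yields
\[
\mathrm{KL}(Pr\|Qr)\le(1-\eps)\,\mathrm{KL}(P\|Q).
\]
Now let $(U,V)\to W\to(Z,J)$. Take $P$ and $Q$ to be the laws of $W$ given $(U,V)$ and given $V$, and average. This gives
\[
I(U;J\mid V)\le(1-\eps)I(U;W\mid V)=I(U;Z\mid V),
\]
where the equality holds because the erasure is independent of $(U,V,W)$. Together with \eqref{eq:ci}, this shows that $B=0$ in \eqref{eq:ga}. \qed

\section*{eAppendix 2. Proof of Proposition \ref{p:factor}}

Fix an unordered pair of distinct rows $\{x,x'\}$. Put $\rho(y)=p(x',y)/p(x,y)$ and $g=(\max\rho\cdot\min\rho)^{1/2}$. Since $D(x,x')^2=\max\rho/\min\rho$, we have
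\[
D(x,x')^{-1}\le\rho(y)/g\le D(x,x')\qquad\text{for all }y.
\]
Define $r_{xx'}$ to be zero outside these two rows, and set
\[
r_{xx'}(x,y)=\eps D(x,x')\min\Big\{1,\frac{\rho(y)}g\Big\},\qquad
r_{xx'}(x',y)=\eps D(x,x')\min\Big\{\frac g{\rho(y)},1\Big\}.
\]
Row $x'$ of $r_{xx'}\,p$ is $g$ times row $x$, so this matrix has rank at most one. On the two rows, the values of $r_{xx'}$ lie between $\eps$ and $\eps D(x,x')$.

At a cell in row $x$, the values of all these functions sum to at most $\eps\sum_{x'\ne x}D(x,x')\le1$. This proves \ref{a1} and \ref{a2}. Any two cells lie in some pair of rows, and the corresponding selection is at least $\eps$ at both. This proves \eqref{eq:min}, and Proposition \ref{p:crit} applies.

The argument for columns is the same. Finally, $D(x,x')\le1/\eps_2$. Using the smaller alphabet gives the lower bound in \eqref{eq:factor}, and the upper bound is result (ii). \qed

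\section*{eAppendix 3. Proof of Proposition \ref{p:dich}}

\subsection*{Positivity of the intrinsic information}

We first give a short proof of the converse to result (i); compare \cite{mw,ggk}.

\begin{lemma}\label{l:int}
If $\eps>\eps_1$, then $I(X;Y\downarrow Z)>0$.
\end{lemma}
\begin{proof}
Suppose that the intrinsic information is zero, and let $T$ attain it. Put
\[
\theta_\tau=\Pr(T=\tau\mid Z=\mathsf e),\qquad r_\tau(w)=\Pr(T=\tau\mid W=w).
\]
Each $r_\tau$ is null because $I(X;Y\mid T)=0$, and $r_\tau(w)\ge\eps\theta_\tau$. Define
\[
r(w)=\prod_{\tau:\,\theta_\tau>0}\{r_\tau(w)/\theta_\tau\}^{\theta_\tau}.
\]
The table $rp$ is an entrywise weighted geometric mean of positive rank-one tables, so it has rank one. Moreover $r\ge\eps$, and the arithmetic--geometric mean inequality gives $r\le\sum_\tau r_\tau\le1$. Hence $\eps\le\eps_1$.
\end{proof}

Lemma \ref{l:int} shows that there is bound information throughout $(\eps_1,\eps^*)$. In particular, (b) implies (c). If $\eps_1=\eps_2$, results (i) and (ii) exclude bound information at every $\eps$, so (c) implies (a). It remains to show that (a) implies (b).

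\subsection*{Construction of the selections}

Write $a=\eps_1$ and assume that $a<\eps_2$, so that $a<1$. Choose a null selection $r$ with $a\le r\le1$, and let $H=\{w:r(w)=a\}$. Not every cell belongs to $H$, since otherwise $p$ would have rank one and $\eps_1$ would be one. Let $b>a$ be the smallest value of $r$ outside $H$.

Let $\gamma>0$ be small. For every unordered pair of distinct cells $\{w,w'\}$ that meets $H$, we add one selection. Label the pair so that $w\in H$. The new selection has value $\gamma$ at $w$. At $w'$ it has value $\gamma$ if $w'\in H$, and $\gamma^2$ otherwise.

If $w$ and $w'$ share a row or a column, set the selection to zero elsewhere. It is then null. If they do not, we also give it values at the cross cells $k$ and $k'$, as follows.
\begin{enumerate}[label=(\arabic*)]
\item Suppose that $w'\notin H$. Assign $\gamma^{3/2}$ to $k$ and $\gamma^{3/2}\OR(w,w')$ to $k'$.
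\item Suppose that $w'\in H$. Applying \eqref{eq:cancel} to $r$ gives
\[
r(k)r(k')=a^2\OR(w,w')\le(\eps_1/\eps_2)^2<1.
\]
Label the cross cells so that $r(k)<1$. Assign $\gamma^{1/2}$ to $k$ and $\gamma^{3/2}\OR(w,w')$ to $k'$.
\end{enumerate}
In both cases the selection is zero outside the four cells and satisfies \eqref{eq:cancel}, so it is null. Case (2) is where the strict inequality $\eps_1<\eps_2$ is used.

A cell with $r=1$ does not belong to $H$, and it is never the cell $k$ in case (2). The new selections therefore sum to at most $C\gamma^{3/2}$ at such a cell, where $C$ does not depend on $\gamma$. At every other cell their sum tends to zero with $\gamma$. Thus, for small $\gamma$, the new selections together with
\[
r_0=(1-C\gamma^{3/2})\,r
\]
satisfy \ref{a1} and \ref{a2}.

\subsection*{Verification of the overlap}

The contribution of $r_0$ to $O_\lambda(w,w')$ is at least
\[
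\Big\{\frac{\lambda}{r(w')}+\frac{1-\lambda}{r(w)}\Big\}^{-1}-C\gamma^{3/2},
\]
since the first term is at most one. Interchanging the cells replaces $\lambda$ by $1-\lambda$, so there are three cases to check.

If neither cell belongs to $H$, then $O_\lambda\ge b-C\gamma^{3/2}$. If both do, their additional selection contributes $\gamma$, and $O_\lambda\ge a+\gamma-C\gamma^{3/2}$. Finally, suppose that $w\in H$ and $w'\notin H$, and put $c=a(1-a/b)>0$. Then
\begin{align*}
O_\lambda(w,w')
&\ge\frac{a}{1-\lambda(1-a/b)}+\frac{\gamma^3}{\lambda\gamma+(1-\lambda)\gamma^2}-C\gamma^{3/2}\\
&\ge a+c\lambda+\frac{\gamma^2}{\lambda+\gamma}-C\gamma^{3/2}\\
&\ge a+\min(c,1/2)\,\gamma-C\gamma^{3/2}.
\end{align*}
The first line keeps $r_0$ and the additional selection for this pair. The second uses $1/(1-s)\ge1+s$. The third uses the term $c\lambda$ when $\lambda\ge\gamma$ and the fraction when $\lambda<\gamma$.

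For small enough $\gamma$, all three lower bounds exceed $a$, and none depends on $\lambda$. Condition \ref{a3} therefore holds for some $\eps>\eps_1$. Proposition \ref{p:crit} now gives $\eps^*>\eps_1$. \qed

\section*{eAppendix 4. Proof of Proposition \ref{p:exact}}

By result (ii) and monotonicity, the first assertion follows if we construct a family satisfying \ref{a1}, \ref{a2} and \eqref{eq:min} at $\eps=1/t$. Put $N=|\X||\Y|$, so that $L=3N$. We call $(1,2)$ and $(2,1)$ the \emph{light} cells, and we call $(x,y)$ \emph{outer} if $x,y\ge3$. Let $M<N$ be the number of outer cells.

\subsection*{Bounds on the entries}

The two odds ratios of a subtable are reciprocal, so \ref{b1} implies $t\ge L$. Let $x\ge3$. If $\bar p(x,1)=t$, then
\[
\frac{t^2}{\bar p(x,2)}=\OR\{(x,1),(2,2)\}\le\frac{t^2}{L^2},
\]
and so $\bar p(x,2)\ge L^2$. If instead $\bar p(x,2)=t$, comparison with the cell $(1,1)$ gives $\bar p(x,1)\ge L^2$. The same argument applies to each column $y\ge3$. Using \ref{b2}, we conclude that $\bar p\ge L$ at every cell that is not light. By the normalization, $\bar p\le t$ at every cell that is not outer.

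\subsection*{Construction of the selections}

We use three kinds of selection.
\begin{enumerate}[label=(\arabic*)]
\item Let $r_0=(1-M/t)/\bar p$. This is nonnegative because $M<L\le t$.

\item For each outer cell $w=(x,y)$, put
\[
\alpha=\min_{y'\ne y}\bar p(x,y'),\qquad\beta=\min_{x'\ne x}\bar p(x',y).
\]
Apply \ref{b1} to the subtable containing $w$ and the two minimizing cells. Since $\bar p\ge1$, it gives $1\le\bar p(w)\le(t/L)^2\alpha\beta$. We can therefore choose
\[
1\le u\le t\alpha/L,\qquad 1\le v\le t\beta/L,\qquad uv=\bar p(w).
\]
Define
\[
r_w(x',y')=\frac{u^{\mathbf 1(x'=x)}\,v^{\mathbf 1(y'=y)}}{t\,\bar p(x',y')}.
\]

\item For each unordered pair of distinct cells $\{w,w'\}$, of which at least one is outer and neither is light, take a selection with value $1/t$ at both. If the cells share neither a row nor a column, also assign $\OR(w,w')^{1/2}/t$ to both cross cells. Set all other values to zero.
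\end{enumerate}
For the first two kinds, the product with $\bar p$ visibly has rank one. For the third kind this follows from \eqref{eq:cancel}, or from being supported in a single row or column.

\subsection*{Verification of the conditions}

A cross cell in (3) shares a row or a column with an outer cell, so it is not light. At a light cell, the selections thus sum to $(1-M/t)+M/t=1$.

At any other cell, each selection has value at most $1/L$. For $r_0$ this follows from $\bar p\ge L$. For $r_w$ it follows from the bounds on $u$ and $v$ in the row and column of $w$, from $r_w(w)=1/t$, and from $t\ge L$ elsewhere. For the third kind it follows from \ref{b1} and $t\ge L$. A given cell belongs to at most $N-1$ pairs and is a cross cell of at most $N$ pairs. Hence at most $1+M+(N-1)+N\le L$ selections are nonzero there. This proves \ref{a1} and \ref{a2}.

At any cell that is not outer, we have $r_0\ge(1-M/t)/t$, and $r_w\ge1/t^2$ for each outer $w$. For two such cells, the sum in \eqref{eq:min} is therefore at least
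\[
\frac{1-M/t}{t}+\frac{M}{t^2}=\frac1t .
\]
For an outer cell $w$ and a light cell, $r_w$ equals $1/t$ at both. Every remaining pair has its own selection of the third kind. Thus \eqref{eq:min} holds, and Proposition \ref{p:crit} proves the first assertion.

\subsection*{An open set of examples}

Fix the alphabet sizes, choose $t>G>L^2$, and consider
\[
\begin{pmatrix}t&1&t\\1&t&G\\G&t&t^2\end{pmatrix}.
\]
Repeat the third row and the third column as often as needed to reach the required sizes. The resulting table is already in the normalization $\bar p$. Its first subtable has odds ratio $t^2$. Up to reciprocals, every other odds ratio is one of
\[
1,\qquad G,\qquad t^2/G,\qquad t^2/G^2,
\]
and each of these lies in $[1,t^2/L^2)$. The outer entries equal $t^2>L$. Hence $\eps_2=1/t$, and \ref{b1} and \ref{b2} hold strictly.

For any null selection $r$, the rank-one condition gives
\[
t^4\,r(1,1)r(2,2)r(3,3)=G^2\,r(1,2)r(2,3)r(3,1)\le G^2 .
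\]
It follows that $\eps_1/\eps_2\le(G^2/t)^{1/3}$, which is less than $\eta$ for large $t$. The odds ratios, the normalized table and this cycle bound all vary continuously with $p$. The strict inequalities therefore persist on a neighborhood. The example in the main text has $L=27$ and $G=1000$. \qed

\section*{eAppendix 5. Proof of Proposition \ref{p:limit}}

\subsection*{An inequality for rank-one tables}

We claim that every nonnegative $m\times m$ table $R$ of rank at most one satisfies
\begin{equation}\label{eq:rank}
\sum_{i,j}\sqrt{R(i,i)R(j,j)}
\le(2\ell+1)\Big\{\sum_iR(i,i)+4\sum_{i<j}R(i,j)\Big\}+2q\sum_{i,j}R(i,j).
\end{equation}
By continuity we may suppose that $R$ is positive. Write $R(i,j)=s_is_j\theta_i/\theta_j$, where $s_i=R(i,i)^{1/2}$ and $\theta_i>0$. Place $i$ in the group $\lfloor\log_2\theta_i\rfloor$, and let $T_g$ be the sum of $s_i$ over group $g$.

If $i<j$ lie in the same group, then $s_is_j\le2R(i,j)$. Consequently,
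\[
\sum_gT_g^2\le\sum_iR(i,i)+4\sum_{i<j}R(i,j).
\]
The ordered pairs whose groups differ by at most $\ell$ contribute at most $(2\ell+1)\sum_gT_g^2$ to the left side of \eqref{eq:rank}, because $2T_gT_{g'}\le T_g^2+T_{g'}^2$. For any other pair, one of $\theta_i/\theta_j$ and $\theta_j/\theta_i$ exceeds $2^\ell\ge1/q$. Hence $s_is_j\le q\{R(i,j)+R(j,i)\}$. Adding the two contributions proves \eqref{eq:rank}.

\subsection*{Consequence of a vanishing bound}

Suppose that $B=0$. Both terms in \eqref{eq:ga} are nonnegative, so there is a sequence $J_n$ along which both tend to zero. Let $\pi_n$ be the law of the random posterior table $R=\Pr(W=\cdot\mid J_n)$. The probability simplex is compact, so along a subsequence $\pi_n$ converges weakly to a law $\pi$ with mean $p$. Mutual information is continuous on the simplex and $I(X;Y\mid J_n)\to0$. It follows that $\pi$ is supported on rank-one tables.

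Take distinct diagonal cells $w$ and $w'$, and let $p_0$ be the common probability of the diagonal cells. Set $V=\mathbf 1(W\in\{w,w'\})$. Let $U=W$ when $V=1$, and let $U$ be constant otherwise. With information measured in bits,
\begin{align*}
I(U;J_n\mid V)-I(U;Z\mid V)
&=2p_0\{\eps-H(W\mid J_n,V=1)\}\\
&\ge2p_0\,\eps-2\int\sqrt{R(w)R(w')}\,d\pi_n(R).
\end{align*}
The first line holds because $W$ is a uniform bit given $V=1$. The second applies the standard bound $h(s)\le2\{s(1-s)\}^{1/2}$ for the binary entropy to each posterior. The left side has limit superior at most zero, and therefore
\[
\int\sqrt{R(w)R(w')}\,d\pi(R)\ge\eps p_0 .
\]
This also holds when $w=w'$, since the integral is then $p_0$.

Integrating \eqref{eq:rank} against $\pi$ and dividing by $p_0$, we obtain
\[
\eps m^2\le(2\ell+1)(m+2qm^2)+2qm^2 .
\]
Thus $B=0$ implies $\eps\le4(\ell+1)(q+1/m)$, as required. \qed

\end{document}
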